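# Manhattan geodesics and the isometry type of the space of metric structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cantrell and Reyes constructed an $\mathrm{Out}(\Gamma)$-invariant geodesic bicombing on the space of metric structures of a non-elementary hyperbolic group $\Gamma$. We prove that it is preserved by every isometry between two such spaces. We also prove that all non-elementary torsion-free hyperbolic groups have isometric spaces of metric structures. Torsion produces at most one further isometry type, and the metric completion is the same for all non-elementary hyperbolic groups.

## 1. Introduction

Throughout, $\Gamma$ and $\Gamma'$ are non-elementary hyperbolic groups. We write $\mathcal D_\Gamma$ for the left-invariant hyperbolic pseudo metrics on $\Gamma$ that are quasi-isometric to a word metric. Their rough similarity classes form the space $\mathscr D_\Gamma$ of *metric structures*, with distance
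$$\Delta([d],[d_*])=\log\big(\mathrm{Dil}(d,d_*)\,\mathrm{Dil}(d_*,d)\big),\qquad \mathrm{Dil}(d,d_*)=\sup_p\frac{\ell_d[p]}{\ell_{d_*}[p]}.$$
Here $\ell_d$ is the stable translation length and $p$ ranges over the elements of infinite order.

Cantrell and Reyes [CR, Theorems 1.2 and 4.16] placed any two distinct points $\rho,\rho_*$ on a bi-infinite *Manhattan geodesic* $\sigma^{\rho_*/\rho}_\bullet$, and showed that this bicombing is $\mathrm{Out}(\Gamma)$-invariant. The endpoints of these geodesics form the *Manhattan boundary* $\partial_M\mathscr D_\Gamma$.

### 1.1. Isometries and Manhattan geodesics

The construction in [CR] uses growth rates in $\Gamma$. Our first result is that the outcome depends only on the metric space.

**Theorem 1.1.** *Every surjective isometry $\Phi:\mathscr D_\Gamma\to\mathscr D_{\Gamma'}$ satisfies $\Phi\circ\sigma_\bullet^{\rho_*/\rho}=\sigma_\bullet^{\Phi(\rho_*)/\Phi(\rho)}$ for all $\rho\ne\rho_*$.*

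### 1.2. The isometry type

For Outer space, all isometries come from outer automorphisms [FM]. For $\mathscr D_\Gamma$ the situation is very different. Say that $\Gamma$ has *mirror type* if some element acts on $\partial\Gamma$ with order two, and *free type* otherwise. Mirror type means equivalently that some element interchanges two boundary points. Groups without elements of order two have free type.

**Theorem 1.2.** *If $\Gamma$ and $\Gamma'$ have the same type, then $\mathscr D_\Gamma$ and $\mathscr D_{\Gamma'}$ are isometric. The isometry can be chosen to come from a linear bijection between the spans of the translation length functions. It then extends to a bijection $\partial_M\mathscr D_\Gamma\to\partial_M\mathscr D_{\Gamma'}$ that respects endpoints of Manhattan geodesics.*

Thus $\mathscr D_\Gamma$ is isometric to $\mathscr D_{F_2}$ or to $\mathscr D_{\mathrm{PSL}_2(\mathbb Z)}$, and to the former whenever $\Gamma$ is torsion-free. We do not know whether these two models are isometric to each other. Their completions are.

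**Corollary 1.3.** *For every $\Gamma$, the completion of $\mathscr D_\Gamma$ is isometric to the space of rays of strictly positive continuous affine functions on the Poulsen simplex, with Hilbert's metric.*

**Corollary 1.4.** *For every $\Gamma$ and $n$, the group $\mathrm{Aut}(F_n)$ has a metrically proper isometric action on $\mathscr D_\Gamma$ that preserves the Manhattan bicombing.*

### 1.3. Earlier work

The metric $\Delta$ was studied by Oregón-Reyes [OR], and the linear span of $\mathcal D_\Gamma$ appears in the work of Cantrell, Reyes and Sert [CRS]. Two recent papers come closest to Theorem 1.2. For torsion-free $\Gamma$, Cantrell, Martínez-Granado and Reyes [CMR] identify the completion of $\mathscr D_\Gamma$ with a space of reparameterizations of the geodesic flow of $\Gamma$. Cantrell, Carrasco, Corso and Rodríguez Hertz [CCCR] extend Manhattan geodesics to quasimorphisms on subshifts, and obtain isometric embeddings of spaces of metric structures into the resulting moduli spaces. Theorem 1.2 gives surjective isometries between the spaces of different groups, before completion.

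Isometries of Hilbert's metric have an extensive theory; see [LRW, W], and [KR] for recent results and references. Our direct proof of Theorem 1.1 follows Walsh's idea of recognizing ratios of functionals among the horofunctions. The proof of Theorem 1.2 draws on Manning's auxiliary subshifts [M], on flow equivalence of subshifts [F], and on the idea of matching geodesics up to boundedly many errors, from the cylinders of Rips and Sela [RS, PSZ]. No results of these papers are used.

Section 2 describes $\mathscr D_\Gamma$ through an ordered vector space, and Section 3 proves Theorem 1.1. Section 4 constructs isomorphisms between spaces of functions on words. Section 5 encodes geodesics of $\Gamma$ by words. Theorem 1.2 and its corollaries are proved in Section 6.

## 2. Preliminaries

Fix a finite symmetric generating set $S$, with word length $|\cdot|$ and Gromov product $(\cdot|\cdot)$ based at the identity $o$. Bounds may depend on the groups, graphs and functions under discussion, but never on individual elements or words.

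Let $Q(\Gamma)$ consist of the functions $f:\Gamma\to\mathbb R$ such that $f(g^{-1})-f(g)$ is bounded and, for every $R$,
$$\sup\{|f(gh)-f(g)-f(h)|:(g^{-1}|h)\le R\}<\infty .$$
Let $V(\Gamma)$ be its quotient by the bounded functions. We order it by declaring $f\ge0$ when $f$ is bounded below. The class $u$ of $|\cdot|$ is an order unit. Put
$$V^{++}=\{f: f\ge\epsilon u\text{ for some }\epsilon>0\},\qquad f[p]=\lim_n f(p^n)/n.$$

**Lemma 2.1.** *The map $d\mapsto d(o,\cdot)$ identifies $\mathscr D_\Gamma$ with the rays in $V^{++}$, and $\partial_M\mathscr D_\Gamma$ with the remaining rays of non-zero elements $f\ge0$. We have $f\ge0$ if and only if $f[p]\ge0$ for all $p$. Hence $\Delta$ is Hilbert's metric, and Manhattan geodesics are the intersections of $\mathscr D_\Gamma$ with projective lines.*

*Proof.* By definition [CR, Section 1.2], $\mathscr D_\Gamma\cup\partial_M\mathscr D_\Gamma$ is represented by the left-invariant pseudo metrics with $\ell_d\not\equiv0$ and $(x|y)_{o,d}\le C(x|y)+C$. These give non-negative elements of $V(\Gamma)$.

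Conversely, let $f\ge 0$ be represented by a symmetric function. If $m$ is a quasi-center of $o,g,gh$, then
$$f(g)+f(h)-f(gh)=2f(m^{-1}g)+O(1).$$
This lies between $-C$ and $C(g^{-1}|h)+C$. Adding a large constant away from $o$ therefore gives a pseudo metric satisfying the displayed bound on Gromov products. It lies in $\mathcal D_\Gamma$ exactly when $f\in V^{++}$ [CR, Remark 3.3].

By [CR, Theorem 1.1], $d-\mathrm{Dil}(d,d_*)d_*$ is bounded above for $d,d_*\in\mathcal D_\Gamma$. Applying this to $Cu$ and $f+Cu$, with $C$ large, gives the criterion for $f\ge0$. In particular, $f[\cdot]\equiv0$ forces $f=0$.

A Manhattan geodesic consists of linear combinations of two pseudo metrics [CR, Proposition 4.1]. It thus lies in a projective interval isometric to $\mathbb R$, and being bi-infinite it fills that interval. ∎

So Theorem 1.2 reduces to finding a linear order isomorphism $V(\Gamma)\cong V(\Gamma')$. We will define function spaces $Q(X)$ on other sets $X$, and form the ordered quotients $V(X)$ in the same way. To prove $V(X)\cong V(X')$, it suffices to give maps $X\rightleftarrows X'$ whose pullbacks preserve these spaces and are mutually inverse modulo bounded functions.

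## 3. Isometries preserve Manhattan geodesics

We first show that each functional $f\mapsto f[p]$ has approximate peak functions. The construction is a variant of the counting functions of Epstein and Fujiwara [EF].

**Lemma 3.1.** *Let $p$ have infinite order, let $\mathcal F\subset V^{++}$ be finite, and let $\epsilon>0$. There are $k,y\ge0$ with*
$$k\le z/z[p]\le y\quad(z\in\mathcal F),\qquad k[p]\ge1-\epsilon,\qquad y[p]\le1+\epsilon .$$

*Proof.* Normalize so that $z[p]=1$ for $z\in\mathcal F$. Let $d'\in\mathcal D_\Gamma$ be the weighted word metric in which the elements of $S$ have length $1$ and the *jumps* $p^{\pm n}$ have length $A$. Put $k=(|\cdot|-d'(o,\cdot))/u[p]$. Then $k\ge0$ and $k[p]\ge1-A/(nu[p])$. It suffices to prove $k\le z$ for some $A$ independent of $n$.

Take a $d'$-shortest path $o=x_0,\dots,x_r=g$, with $N$ jumps and $b$ other steps. Put $t_i=\max_{l\le i}(x_l|g)$. Since $x\mapsto(x|g)$ is $1$-Lipschitz, the intervals $[t_{i-1},t_i]$ belonging to jumps have total length at least $|g|-b$. By hyperbolicity, each corresponding segment of a geodesic $[o,g]$ has bounded length or stays boundedly close to a coset of $\langle p\rangle$. The value of $z$ on it is therefore its length divided by $u[p]$, up to an error independent of $n$. On the complementary segments $z$ is bounded below. Hence
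$$z(g)\ge(|g|-b)/u[p]-C(N+1),$$
with $C$ independent of $n$ and $A$. For $A\ge Cu[p]$ this gives $z(g)\ge k(g)-C$.

To obtain $y$, choose $C$ with $Cu-z\in V^{++}$ for all $z\in\mathcal F$. The first part gives $k'\le Cu-z$ with $k'[p]\ge Cu[p]-1-\epsilon$. Take $y=Cu-k'$. ∎

**Lemma 3.2.** *Let $\Phi$ be as in Theorem 1.1, and let $p,q\in\Gamma$ have infinite order. There are non-zero positive linear functionals $\alpha,\beta$ on $V(\Gamma')$ such that $z[p]/z[q]=\alpha(z')/\beta(z')$ whenever $\Phi([z])=[z']$.*

*Proof.* Put $h(z)=\log(z[p]/z[q])$. This is a $1$-Lipschitz function on $\mathscr D_\Gamma$, and we may assume it is not constant.

We claim that $h$ is unbounded above. Otherwise $z[p]\le Cz[q]$ for all $z\ge0$. Given $z_1,z_2\in V^{++}$ with $z_i[q]=1$, Lemma 3.1 at $q$ gives $k$ with $0\le(z_i-k)[p]\le C\epsilon$. Letting $\epsilon\to0$ gives $z_1[p]=z_2[p]$, a contradiction. By symmetry, $h$ is also unbounded below.

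Fix a finite $\mathcal F\subset V^{++}$ and a small $\epsilon>0$. Choose $y$ as in Lemma 3.1 at $q$. Then choose $\eta>0$ with $\eta y\le\epsilon z/z[p]$ for $z\in\mathcal F$. Finally choose $k$ as in Lemma 3.1 at $p$. By adding to $\mathcal F$, for this last choice only, an element at which $h$ is large, we can also ensure $k[q]\le\epsilon\eta$. The element $x=k+\eta y$ satisfies
$$\eta z/z[q]\le x\le(1+\epsilon)z/z[p],\qquad h(x)\ge\log\frac{1-\epsilon}{\eta(1+2\epsilon)}.$$
Thus $\Delta(x,z)\le h(x)-h(z)+O(\epsilon)$ for $z\in\mathcal F$. Exchanging $p$ and $q$ gives $x_*$ with $\Delta(z,x_*)\le h(z)-h(x_*)+O(\epsilon)$.

Choose $p',q'\in\Gamma'$ whose associated function $h'$ satisfies $h'(\Phi x)-h'(\Phi x_*)\ge\Delta(x,x_*)-\epsilon$, and put $e=h'\circ\Phi-h$. Since $h$ and $h'\circ\Phi$ are $1$-Lipschitz, for $z\in\mathcal F$ we get
$$e(x_*)-\epsilon\le e(x)\le e(z)+O(\epsilon)\le e(x_*)+O(\epsilon).$$
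So $e$ is constant on $\mathcal F$ up to $O(\epsilon)$. The positive functionals taking the value $1$ at a fixed order unit form a weak-$*$ compact set. Normalize the evaluations at $p'$ and $q'$, and pass to a limit as $\mathcal F$ grows and $\epsilon\to0$. Rescaling one of the two limits finishes the proof. ∎

*Proof of Theorem 1.1.* Take distinct rays $[z_0'],[z_1']\in\mathscr D_{\Gamma'}$. For $t\in[0,1]$, let $[z_t]=\Phi^{-1}[(1-t)z_0'+tz_1']$, normalized by $z_t[q]=1$ for a fixed $q$. By Lemma 3.2, the functions $t\mapsto z_t[p]$ and their pairwise quotients are rational of degree at most one. Any two non-constant ones therefore share their zero or their pole in $\mathbb{RP}^1$. Consequently they all share a pole, or they all share a zero.

In the second case there are $A,B>0$ such that, for all $p$,
$$z_{1/2}[p]=F(z_0[p],z_1[p]),\qquad F(s,t)=(A/s+B/t)^{-1}.$$
Choose $p,r$ for which the vectors $(z_0[p],z_1[p])$ and $(z_0[r],z_1[r])$ are not proportional. Then $p,r$ have no common fixed point in $\partial\Gamma$, so $z[p^nr^n]/n\to z[p]+z[r]$ for every $z$. Thus $F$ is additive on these two vectors. This is impossible, since $F$ is strictly superadditive on non-proportional positive vectors.

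So there is a common pole, which means that $z_t$ is a linear combination of $z_0$ and $z_1$. Hence $\Phi^{-1}$ preserves collinearity, and by symmetry so does $\Phi$. Lemma 2.1 finishes the proof, as Manhattan geodesics are parametrized by arc length. ∎

## 4. Words and glue

All graphs in this section are directed and carry a *reversal* $x\mapsto\bar x$. This is an involution on vertices and edges that reverses the direction of paths. Objects fixed by reversal are *palindromes*. A function on paths is *quasi-additive* if $f(\bar w)-f(w)$ and $f(ww')-f(w)-f(w')$ are bounded.

### 4.1. Glue

A *glue graph* is a finite strongly connected graph with at least three edges and with two vertices $+,-$, which reversal exchanges. It has *mirror type* if it has a palindromic edge, and *free type* otherwise. Let $G$ be its set of finite paths, including the trivial ones. Let $G^{\epsilon\epsilon'}$ be the set of paths from $\epsilon$ to $\epsilon'$.

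Call a map between sets of paths *bounded* if it alters each path only by removing and adding boundedly many edges at its ends. For this purpose a formal symbol $\varnothing$ counts as a path without edges. Write $[m]=\{1,\dots,m\}$.

**Lemma 4.1.** *There are bounded bijections*

1. $\beta_{m,m'}:[m]\times G\times[m']\to G$, *with* $\overline{\beta_{m,m'}(i,g,i')}=\beta_{m',m}(i',\bar g,i)$;
2. $G^{\epsilon\epsilon'}\to G$, *which together commute with reversal;*
3. $\kappa:G\sqcup\{\varnothing\}\to G$, *which commutes with reversal if $G$ has mirror type.*

*Proof.* The graph is not a cycle. So for any $\epsilon$ and $m$ there are paths $w_{i,\pm}$ from $\epsilon$ to $\pm$, for $i\in[m]$, none an initial segment of another. If $g$ and $\bar g$ start at $s$ and $s'$, send $(i,g,i')$ to $w_{i,s}\,g\,\overline{w_{i',s'}}$. This is a bounded injection $[m]\times G\times[m]\to G^{\epsilon,-\epsilon}$ commuting with reversal. Appending an edge gives an injection into $G^{\epsilon\epsilon}$. For (3), precompose with $g\mapsto(1,g,1)$ and $\varnothing\mapsto(2,c,2)$, where $c$ is an edge, palindromic if possible.

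Thus each domain admits bounded injections to and from $G$. The Schröder–Bernstein bijection agrees at each point with one injection or with the inverse of the other, so it is bounded. It is canonical, so it commutes with reversal when both injections do. When reversal exchanges two domains, define the bijection on one and transport it to the other. ∎

### 4.2. Blocks

For $g,h\in\Gamma$, write $g\sim_Rh$ if $h=xg^{\pm1}y$ with $|x|,|y|\le R$. A *labelled set* is a non-empty set $E$ with a reversal and a map $\lambda:E\to\Gamma$. We require the fibers of $\lambda$ to have bounded size, and $\lambda(\bar e)\sim_R\lambda(e)$ for some fixed $R$.

Say that $e$ is an *$R$-sum* of $e'$ and $e''$ if, for some $g,h$ with $|gh|=|g|+|h|$,
$$\lambda(e)\sim_Rgh,\qquad\lambda(e')\sim_Rg,\qquad\lambda(e'')\sim_Rh.$$
A function on $E$ is *admissible* if, for each $R$, the quantity $f(e)-f(e')-f(e'')$ is bounded on $R$-sums. Fixing $e''$ shows that $f$ then takes boundedly different values on elements with $\sim_R$-related labels. The admissible functions on $\Gamma$ itself form $Q(\Gamma)$.

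Two labelled sets are *equivalent* if, for some $R$, each label of either is $\sim_R$-related to a label of the other. They then have the same admissible functions modulo bounded ones.

Fix $G$. A *block set* is a labelled set satisfying the following condition:

- if $G$ has free type, it contains no palindromes;
- if $G$ has mirror type, there is an $R$ such that each palindrome is an $R$-sum of some element with itself. We call that element a *half* of the palindrome.

Let $E*G$ be the set of finite *words* whose entries lie alternately in $E$ and in $G$, with no incidence conditions. Let $Q(E*G)$ consist of the functions $f$ such that:

- $f|_E$ is admissible;
- $f(\bar x)-f(x)$ is bounded;
- $f(x)-f(x')-f(x'')$ is bounded whenever $x',x''$ arise by cutting $x$ between two entries or inside a glue entry.

Applying a bounded map to one glue entry changes such an $f$ by a bounded amount. Accordingly, a map of words preserves the last condition if it commutes with cutting up to boundedly many bounded changes.

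**Lemma 4.2.** *If $E,E'$ are equivalent block sets, then $V(E*G)\cong V(E'*G)$.*

*Proof.* We first show that blocks can be duplicated. Given a bounded function $m:E\to\mathbb N$, let $E^m$ consist of the triples $(i,e,i')$ with $i\in[m(e)]$ and $i'\in[m(\bar e)]$. Such a triple has label $\lambda(e)$ and reversal $(i',\bar e,i)$.

In a word of $E^m*G$, replace each glue entry $g$ lying between $(i,e,i')$ and $(l,e',l')$ by $\beta_{m(\bar e),m(e')}(i',g,l)$. Then erase the indices. This commutes with reversal and is invertible except for the two outermost indices, which can be restored arbitrarily. In both directions, each new entry depends only on adjacent entries. Hence $V(E^m*G)\cong V(E*G)$. Taking $m=1$ on palindromes and on one member of each pair $e\ne\bar e$, we see that we may add boundedly many copies of each such pair.

Next we remove palindromes, which occur only in mirror type. Using $m\equiv2$, we may assume that every palindrome $e$ has a non-palindromic half. For each $e$, add a new pair $e^\circ,\overline{e^\circ}$, copied from such a half and its reversal. The label of a half determines that of $e$ up to boundedly many choices, so this is allowed.

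Now rewrite each palindromic block $e$ as $e^\circ\,\varnothing\,\overline{e^\circ}$. Apply $\kappa$ to the middle entry of every pattern $e^\circ\,g\,\overline{e^\circ}$, with $g\in G\sqcup\{\varnothing\}$. Distinct patterns do not overlap, so we get a bijection onto the words without palindromic blocks. It commutes with reversal. It induces an isomorphism because admissible functions satisfy $f(e)=2f(e^\circ)+O(1)$.

We may thus assume that neither $E$ nor $E'$ has palindromes. Then $E\sqcup E'$ arises from either set by adding copies and making bounded changes to their labels. ∎

In particular, all finite block sets give the same space, which we call $V_G$. It does not depend on $\Gamma$.

**Lemma 4.3.** *Let $\mathcal R$ be a graph on the vertices $\pm$ that contains the glue graph. Suppose its edges are labelled, and those outside the glue graph form a block set $E$. Let $\mathcal R^*$ be its set of paths, and let $Q(\mathcal R^*)$ consist of the quasi-additive functions that are admissible on edges. Then $V(\mathcal R^*)\cong V(E*G)$.*

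*Proof.* A path has a unique expression $g_0e_1g_1\cdots e_ng_n$ with $e_i\in E$ and $g_i\in G$. Each interior $g_i$ ranges over a set $G^{\epsilon\epsilon'}$ determined by its neighbours. Apply Lemma 4.1(2) to these entries. The inverse map is defined in the same way, after bounded changes to the two outer glue entries. ∎

Given two glue graphs $G,G'$ of the same type, apply the lemma to the graph whose edge set is the disjoint union of theirs. This gives $V_G\cong V_{G'}$. So **$V_G$ depends only on the type of $G$.**

### 4.3. Removing obstructions

Let $L$ be the set of non-trivial paths in a finite graph. If $G$ has free type, assume that this graph has no palindromic vertex or edge. Let $Z\subset L$ contain all edges and be closed under reversal and non-trivial subpaths. An *obstruction* is a path outside $Z$ all of whose proper non-trivial subpaths lie in $Z$. Say that obstructions have *bounded overlap* if there is a $K$ such that each position along any path is interior to at most $K$ occurrences of obstructions.

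Define $Q_0(L*G)$ and $Q_0(Z*G)$ as before, but require only quasi-additivity on blocks in place of admissibility.

**Proposition 4.4.** *If obstructions have bounded overlap, there is a bijection $\phi:Z*G\to L*G$ that fixes every one-block word and satisfies $\phi^*Q_0(L*G)=Q_0(Z*G)$.*

*Proof.* We leave glue at the ends of a word untouched. Write the rest as a sequence of edges $a_1\cdots a_n$. Each *gap* between consecutive edges is either *empty*, containing $\varnothing$, or *filled* by an element of $G$. The word lies in $L*G$ when every gap at which $a_ia_{i+1}$ is not a path is filled. It lies in $Z*G$ when, in addition, every obstruction occurring in $a_1\cdots a_n$ has a filled interior gap.

Identify each occurrence of an obstruction with the interval $I$ of its interior gaps. The first and last gaps of these intervals are called *special*. No such interval contains another. Hence each meets at most $2K$ of them and contains at most $4K$ special gaps.

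The map $\phi$ will change only the contents of special gaps, so fix all other data. Call $I$ *active* if its non-special gaps are empty. We need a bijection from the fillings of the special gaps in which every active interval has a filled gap, to all fillings.

A *marking* chooses, in each active $I$, a left mark and a right mark among its special gaps. The two marks may coincide. Suppose that choices of marks are assigned to a gap. Enumerate the possibilities for the left marks lexicographically from left to right, and those for the right marks from right to left. This gives a set $[m]\times[m']$ of bounded size. The map $\beta_{m,m'}$ absorbs these choices into the glue at that gap, and its inverse releases them, compatibly with reversal.

We also need a map $\kappa$ at each special gap, compatibly with reversal. In mirror type, use Lemma 4.1(3). In free type, the gap lies over a vertex $v\ne\bar v$. Use $\kappa$ over one vertex in each such pair, and its conjugate by reversal over the other.

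Now perform three steps.

1. Let $J$ be the set of filled special gaps. For each active $I$, assign a choice of left mark in $I\cap J$ to the first gap of $I\cap J$. Assign a choice of right mark in $I\cap J$ to the last gap of $I\cap J$. Release all these choices. This is a bijection onto the pairs (filling, marking) in which every marked gap is filled.
2. Apply $\kappa$ at every unmarked special gap. This is a bijection onto the pairs in which every special gap is filled and the marking is arbitrary.
3. For each active $I$, absorb the left mark at the first gap of $I$ and the right mark at its last gap. Then apply $\kappa^{-1}$ at every special gap. This is a bijection onto all fillings.

The composition $\phi$ commutes with reversal and acts by a bounded map at each gap. It fixes words without obstructions.

It remains to compare $\phi$ with cutting. A cut destroys at most $K$ intervals, so at most $2K$ gaps cease to be special. This changes the activity or the set of special gaps of boundedly many other intervals. In each step above, and in its inverse, a gap interacts only with the special gaps of the intervals containing it. There are boundedly many of these. So the cut affects the output at boundedly many gaps, and at each of them by a bounded change. Both $\phi$ and $\phi^{-1}$ therefore preserve $Q_0$. ∎

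## 5. Bundles of geodesics

Fix $D$ with the following two properties. Bi-infinite geodesics in $\Gamma$ with the same ordered endpoints can be parametrized to stay within $D$ of each other. A geodesic segment whose ends are within $R$ of another geodesic lies within $D$ of it, except within distance $R+D$ of its ends. To *trim* a path is to delete boundedly many edges at each end.

### 5.1. Strands and sections

The shortlex geodesic words form a regular language [ECH, Chapters 2 and 3], which is closed under subwords. Take a deterministic automaton for it whose states are all reachable and accepting. Form the graph with vertices $(g,q)$, for $g\in\Gamma$ and $q$ a state, and with an edge $(g,q)\to(gs,q')$ for each transition $q\xrightarrow{s}q'$. Let $T$ be the disjoint union of this graph and its opposite, with reversal exchanging the two copies.

The group $\Gamma$ acts freely and cocompactly on $T$. We measure distances in $T$ after projecting to $\Gamma$. Directed paths project to geodesics, and any two elements of $\Gamma$ are joined by such a projection. Moreover:

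$$\text{two vertices of }T\text{ are joined by at most one directed path.}\tag{5.1}$$

A *strand* is an unparametrized bi-infinite directed path in $T$. A *bundle* is a non-empty set of pairwise disjoint strands with the same ordered endpoints. The number of strands in a bundle is bounded. By compactness, any two distinct boundary points are joined by a strand.

**Lemma 5.1.** *There is a constant $D_1$ and a rule assigning to each bundle a sequence $(c_n)_{n\in\mathbb Z}$ of* sections, *indexed up to a shift, with the following properties.*

1. *Each $c_n$ has diameter at most $D_1$ and consists of one vertex on each strand.*
2. *The section $c_{n+1}$ arises by advancing some vertices of $c_n$ by one edge.*
3. *The rule commutes with $\Gamma$ and with reversal.*
4. *Whether a choice of vertices is a section, and if so the adjacent sections, depends only on the $D_1$ edges on either side of it along each strand.*

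*Proof.* Parametrize the strands $s_1,\dots,s_k$ to stay within $2D$ of one another. For a vertex $x$ of the bundle, let $\pi_i(x)$ be the mean of the times at which $s_i$ is closest to $x$. Put $\pi=\frac1k\sum_i\pi_i$, so that $|\pi(s_i(t))-t|\le4D$.

Fix an integer $m>4D$. Define the *height* of the edge from $s_i(t)$ to $s_i(t+1)$ as the mean of $\pi(s_i(t'))$ over $t-m<t'\le t+m$. This height is within $4D$ of $t+\frac12$, and heights increase strictly along each strand. Reparametrizing the strands adds a common constant to all heights, and reversal negates them. Height differences between nearby edges are determined locally.

Take as sections the choices of one vertex per strand for which all preceding edges are strictly lower than all following edges. The four properties follow. ∎

Fix an integer $M$, large compared with $D$ and $D_1$. We will enlarge it once, in Section 6. The *window* $r_n$ consists of $c_n$ and the $M$ edges on either side of it along each strand. Let $H(B)$ be the finite group of elements preserving the bundle $B$ and each of its sections.

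**Lemma 5.2.**

1. *If two bundles share a window, following the first up to that window and the second afterwards gives a bundle. Its windows are those of the first bundle and then those of the second.*
2. *Consider $k$ disjoint finite directed paths whose initial vertices are within $R$ of each other, and likewise for their terminal vertices. After trimming by an amount depending on $R$, they lie on distinct strands of a $k$-strand bundle.*
3. *Suppose a finite group $H$ fixes consecutive windows of a $k$-strand bundle. After trimming, these are windows of a $k$-strand bundle $B'$ with $H\le H(B')$.*

*Proof.* (1) The spliced paths are strands with common endpoints. Suppose two of them meet, at a vertex before the common section on one and after it on the other. They are parallel geodesics, so this vertex is at most $2D+D_1$ edges from the section along each. That contradicts disjointness within the window. Lemma 5.1(4) gives the assertion about windows.

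(2) Parametrized synchronously, the paths stay within some distance $R'=R'(R)$. The tuples of simultaneous subpaths of length $R'$ fall into finitely many $\Gamma$-orbits. So an orbit repeats within bounded distance of each end, and we can continue the paths periodically from there. The resulting strands stay within $R'$ of one another. They are disjoint, since an intersection would be visible in one of these tuples.

(3) The pairs $(r_n,H)$ fall into finitely many orbits. Near each end we therefore find $n<n'$ and $g$ with $gr_n=r_{n'}$ and $gHg^{-1}=H$. Continue periodically using (1). ∎

### 5.2. A finite graph

In the presence of torsion, the $\Gamma$-orbits of consecutive windows need not determine a bundle up to translation. We add data to correct this.

Number the strands of $B$, or equivalently the vertices of $c_n$. The group $\Gamma$ acts freely on numbered windows. Fix a total order on the finite set of orbits of numbered pairs of consecutive windows. Compare numberings lexicographically by the orbits of $(r_n,r_{n+1}),(r_{n+1},r_{n+2}),\dots$. This defines a preorder $\preceq_n^+$ on the numberings of $c_n$. By freeness, two numberings tie along $r_n,\dots,r_{n'}$, where $n'>n$, exactly when they differ by an element of $\Gamma$ fixing all these windows. Define $\preceq^-_n$ in the same way using the reversed bundle.

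The $n$th *view* of $B$ is $v_n=(r_n,\preceq_n^-,\preceq_n^+)$. Let $\widetilde\Sigma$ be the graph whose vertices are views and whose edges are pairs of consecutive views of a bundle. The quotient $\Sigma=\Gamma\backslash\widetilde\Sigma$ is a finite graph with reversal.

**Lemma 5.3.**

1. *Every view of $B$ has stabilizer $H(B)$. Paths in $\Sigma$ lift to $\widetilde\Sigma$ uniquely up to translation.*
2. *Splicing two bundles at a common view preserves the views on either side. Thus every finite path in $\widetilde\Sigma$ comes from a bundle.*
3. *Any two views are joined by boundedly many paths.*
4. *If $\Gamma$ has free type, then $\Sigma$ has no palindromic vertex or edge.*

*Proof.* (1) Suppose $g$ fixes $v_n$, and let $\nu$ be a $\preceq_n^+$-minimal numbering. Then $g\nu$ is also minimal, so $g\nu=g'\nu$ for some $g'$ fixing all later windows. Freeness gives $g=g'$. The same argument applies to earlier windows, so $g\in H(B)$. The converse is clear. In particular, the stabilizer of a view fixes every edge at that view, which gives unique lifting.

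(2) For $l<n$, the preorder $\preceq_l^+$ is determined by $r_l,\dots,r_n$ and $\preceq_n^+$. The symmetric statement holds for $\preceq^-$. Now use Lemma 5.2(1).

(3) By (5.1), a matching between the two end sections determines the intervening strands. The windows and preorders are then determined too.

(4) Such a palindrome gives a bundle $B$ and an element $g$ for which $v\mapsto g^{-1}\bar v$ fixes a view of $B$ or exchanges two consecutive views. Then $g^2\in H(B)$, and $g^{-1}\bar B$ shares a view with $B$. If $\xi$ is the forward endpoint of $B$, splicing gives a bundle from $g^{-1}\xi$ to $\xi$. Thus $g\xi\ne\xi=g^2\xi$, and $\Gamma$ has mirror type. ∎

Label a path in $\Sigma$ by $x^{-1}y$, where $x,y\in\Gamma$ lie under the first and last sections of a lift. By Lemma 5.3(3), the fibers of this labelling have bounded size. Paths in $\widetilde\Sigma$ are uniform quasi-geodesics.

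The *rank* of a $k$-strand bundle $B$ is the pair $(k,|H(B)|)$. We order ranks lexicographically. Only finitely many occur, and they do not depend on $M$. By Lemma 5.3(1), the rank can be read from any view, so it is constant along paths.

### 5.3. Singular paths

Fix a rank $j$. A path is *singular* if all vertices of its sections lie within $D$ of a single bundle of rank greater than $j$. By the choice of $D$, a path that stays boundedly close to such a bundle becomes singular after trimming.

**Lemma 5.4.** *For each $R$ there is a $C$ with the following property. Let $P,P'$ be paths in $\widetilde\Sigma$ of rank at least $j$, whose corresponding endpoints are within $R$. After deleting at most $C$ edges, they split into subpaths $P_i,P_i'$, at most $C$ in number. Corresponding endpoints of $P_i$ and $P_i'$ are within $C$, and either $P_i=P_i'$ or both are singular.*

*Proof.* If either path has rank greater than $j$, both are singular after trimming. Otherwise they come from bundles $B,B'$ of rank $j=(k,h)$.

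By (5.1), a strand of $B$ meets a strand of $B'$ in a subpath, if at all. So there are at most $2k^2$ vertices at which two strands merge or separate. Cut $P$ and $P'$ near these vertices and trim. On each remaining pair of pieces, there are two possibilities.

First, some strand of $B'$ may be disjoint from all strands of $B$. Lemma 5.2(2) then gives a nearby bundle with $k+1$ strands. So both pieces are singular after trimming.

Otherwise the strands coincide. After trimming, the pieces have common windows $r_a,\dots,r_b$. Let $a'>a$ be least such that the group fixing $r_a,\dots,r_{a'}$ has order $h$. Define $b'<b$ symmetrically. By Lemma 5.2(3), the portions before $a'$ and after $b'$ are singular after trimming. The same holds for the whole piece if $a'$ does not exist.

If $a'$ exists, the group of order $h$ just described equals both $H(B)$ and $H(B')$. For $n\ge a'$, two numberings that tie along $r_n,\dots,r_a$ differ by an element of this group. They then tie forever in both bundles. Hence the preorders $\preceq_n^-$ agree. Similarly, the preorders $\preceq_n^+$ agree for $n\le b'$. So the views coincide between $a'$ and $b'$. ∎

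**Proposition 5.5.** *Let $G$ have the same type as $\Gamma$. Let $L$ be the non-empty set of non-trivial paths in a reversal-invariant subgraph of $\Sigma$ whose vertices have rank at least $j$. Let $Z\subset L$ consist of the edges and the singular paths. Then:*

1. *a quasi-additive function on $L$ is admissible if and only if its restriction to $Z$ is admissible;*
2. $V(L*G)\cong V(Z*G)$.

*Proof.* Both sets are block sets. In free type, use Lemma 5.3(4). In mirror type, the first half of a palindromic path, rounded up, is a half.

(1) Suppose $f|_Z$ is admissible. If two paths have $\sim_R$-related labels, then after possibly reversing one they have lifts with nearby endpoints. Lemma 5.4 shows that their values differ by a bounded amount. Given an $R$-sum, cut the path representing the sum near the junction of the two summands. Quasi-additivity now gives admissibility. The converse is immediate.

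(2) We check bounded overlap. Suppose that obstructions $[a_i,b_i]$ occur in a lifted path, with
$$a_1<\dots<a_m<t<b_1<\dots<b_m .$$
For $i>1$, the path $[a_i,b_{i-1}]$ is a proper subpath of an obstruction and has at least two edges. So it lies within $D$ of a bundle $B_i$ of rank greater than $j$. Discard boundedly many indices so that these paths are long, and orient each $B_i$ in the direction of the path.

Choose a view of $B_i$ whose section is within $D+D_1$ of the section at $t$. There are boundedly many such views. If $m$ is large, $B_i$ and $B_{i'}$ therefore share this view for some $i<i'$. Splice the past of $B_i$ to the future of $B_{i'}$. The new bundle still has rank greater than $j$. It agrees with both bundles for $M$ edges around the splice, and $M$ is large compared with $D$ and $D_1$. Hence $[a_i,b_{i'-1}]$ lies within $D$ of it. This path contains the obstruction $[a_i,b_i]$, a contradiction.

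Proposition 4.4 now gives $\phi$, with $(\phi^*f)|_Z=f|_Z$. By (1), its pullback maps $Q(L*G)$ onto $Q(Z*G)$. ∎

Let $L_j$ be the set of all non-trivial paths in $\Sigma$ of rank at least $j$. For $L=L_j$, the set $Z$ is equivalent to $L_{j^+}$, where $j^+$ is the next rank. If $j$ is the highest rank, $Z$ is finite. Lemma 4.2 and downward induction give the following.

**Corollary 5.6.** *For every rank $j$ and every $G$ of the same type as $\Gamma$, we have $V(L_j*G)\cong V_G$.* ∎

## 6. The isometry type of $\mathscr D_\Gamma$

It remains to find a glue graph inside $\Gamma$ itself.

### 6.1. A marker

The endpoint pairs of bundles of rank at least a given value form a closed subset of the space $\partial^2\Gamma$ of ordered pairs of distinct boundary points. Indeed, a subsequential limit of bundles with a common window and a common group $H(B)$ is a bundle whose rank is at least as large.

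From now on, $j$ is the largest rank for which this subset is all of $\partial^2\Gamma$. Fix an infinite order element $\gamma_1$. Let $\Lambda$ consist of the endpoint pairs of bundles of rank greater than $j$, together with the orbits of the fixed pairs of $\gamma_1^{\pm1}$. The latter orbits are closed and discrete, and $\partial^2\Gamma$ has no isolated points. So $\Lambda$ is a proper closed subset, invariant under $\Gamma$ and reversal.

Fixed pairs of infinite order elements are dense. Choose $\gamma$ whose fixed pair $(\gamma^-,\gamma^+)$ lies outside $\Lambda$. There is a bound on the length of a segment of a geodesic from $\gamma^-$ to $\gamma^+$ that lies within $D$ of a bundle with endpoints in $\Lambda$. Otherwise, translating by powers of $\gamma$ and taking a limit would put $(\gamma^-,\gamma^+)$ in $\Lambda$. Choose $M$ larger than this bound.

There is a bundle of rank $j$ from $\gamma^-$ to $\gamma^+$. Its views fall into finitely many $\langle\gamma\rangle$-orbits. So they yield a periodic path $P_0$ in $\widetilde\Sigma$ with the same endpoints. Fix an edge $\mathsf m$ of its image in $\Sigma$.

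**Lemma 6.1.**

1. *A path whose sections lie within $D$ of a bundle with endpoints in $\Lambda$ crosses $\mathsf m$ or $\bar{\mathsf m}$ only boundedly close to its ends.*
2. *A path of rank at least $j$ that follows a sufficiently long segment of a translate of $P_0$, at bounded distance and in the same direction, crosses $\mathsf m$.*
3. *For every $g\in\Gamma$, there is a path in $\widetilde\Sigma$ with ends boundedly close to $o$ and $g$ whose first and last edges project to prescribed members of $\{\mathsf m,\bar{\mathsf m}\}$.*

*Proof.* (1) A window at a lift of $\mathsf m$ contains a translate of a segment of length $2M$ of a geodesic from $\gamma^-$ to $\gamma^+$. Apply the choice of $M$.

(2) By (1), singular subpaths of $P_0$ have bounded length. Lemma 5.4 therefore gives a common subpath longer than a period.

(3) Fix two distinct translates of $\gamma^+$ and two distinct translates of $\gamma^-$. Given any point of $\Gamma\cup\partial\Gamma$, at least one member of each pair has bounded Gromov product with it. Choose $\xi$ from either prescribed pair with $(g^{-1}|\xi)$ bounded. Then choose $\eta$ from either prescribed pair with $(\eta|g\xi)$ bounded.

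A bundle of rank at least $j$ from $\eta$ to $g\xi$ passes boundedly close to $o$ and to $g$. Before $o$ and after $g$, it follows translates of $P_0$ or $\bar P_0$, as prescribed. Apply (2) and its reversed version. ∎

Let $\mathcal C$ be the strongly connected component of $\Sigma$ containing $\mathsf m$. By (3), it contains $\bar{\mathsf m}$, and its set $L_{\mathcal C}$ of non-trivial paths is equivalent to $\Gamma$.

**Lemma 6.2.** *If $\Gamma$ has mirror type, then $\mathcal C$ has a palindromic vertex or edge.*

*Proof.* Distinct paths over $\mathcal C$ cannot have the same end views in $\widetilde\Sigma$. Otherwise, close them up in $\mathcal C$ and iterate $n$ times. This gives $2^n$ paths with the same end views, contradicting Lemma 5.3(3).

Let $\tau\in\Gamma$ act with order two on $\partial\Gamma$. It moves some translate $\xi$ of $\gamma^+$, since these translates are dense. Let $P$ be the path of views of a bundle of rank at least $j$ from $\tau\xi$ to $\xi$. The path $\tau\bar P$ has the same endpoints.

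By Lemma 6.1(2), both paths cross $\mathsf m$ or $\bar{\mathsf m}$ at bounded intervals near both ends. So they lie over $\mathcal C$, and near their ends their singular subpaths have bounded length. By Lemma 5.4, they share views arbitrarily far out in both directions. The first paragraph gives $P=\tau\bar P$. Thus $v\mapsto\tau\bar v$ reflects $P$, and it fixes a view or an edge. ∎

### 6.2. Proof of the main result

*Proof of Theorem 1.2.* Mark the point one third of the way along $\mathsf m$, and mark its image under reversal. These are two distinct points; call them $+$ and $-$. A *return path* runs from a marked point to the next marked point it meets. Return paths are the edges of a strongly connected graph $\mathcal R$ on the vertices $\pm$. We label each by the smallest edge path containing it.

Applying Lemma 6.1(3) to large powers of $\gamma_1$, and then Lemma 6.1(1), shows that $\mathcal R$ is infinite. In free type, $\mathcal R$ has no palindromic edge. In mirror type it has one: start at the center of the palindrome from Lemma 6.2, proceed to the first marked point, and adjoin the reversed path. So $\mathcal R$ contains a glue graph $G$ of the same type as $\Gamma$. Let $E$ be the set of its remaining edges.

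*Step 1: $V(\Gamma)\cong V(\mathcal R^*)$.* The labelled sets $\Gamma$, $L_{\mathcal C}$ and $\mathcal R^*$ are equivalent. So we need only show that $Q(\mathcal R^*)$ is the space of admissible functions on $\mathcal R^*$. One inclusion is clear.

Given $f\in Q(\mathcal R^*)$, define $\tilde f$ on $L_{\mathcal C}$ by prolonging each path to marked points along shortest routes. A cut in a path falls within one return path $e$. After prolongation, $e$ is replaced by two return paths of which it is an $R$-sum, for a uniform $R$. Since $f$ is admissible on return paths, $\tilde f$ is quasi-additive.

By Lemma 6.1(1), a singular path lies in a single return path after trimming. So $\tilde f$ is admissible on singular paths and edges. Proposition 5.5(1) shows that $\tilde f$ is admissible, and hence so is $f$.

*Step 2: $V(\mathcal R^*)\cong V_G$.* Let $L$ be the set of non-trivial paths in $\mathcal C$ that avoid $\mathsf m$ and $\bar{\mathsf m}$. Let $Z\subset L$ be as in Proposition 5.5. Trimming and prolonging show that $E$ and $L$ are equivalent. Trimming symmetrically also shows that palindromes in $E$ have halves, so $E$ is a block set. Lemma 4.3, Lemma 4.2 and Proposition 5.5 give
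$$V(\mathcal R^*)\cong V(E*G)\cong V(L*G)\cong V(Z*G).$$

If $j$ is the highest rank, $Z$ is finite and we are done. Otherwise $Z$ is equivalent to $L_{j^+}$. Indeed, each singular path follows a path of higher rank. Conversely, by Lemma 6.1(3), each path of higher rank is followed by a path over $\mathcal C$. After trimming, that path is singular, and by Lemma 6.1(1) it avoids $\mathsf m$ and $\bar{\mathsf m}$. Lemma 4.2 and Corollary 5.6 now give $V(Z*G)\cong V_G$.

Thus $V(\Gamma)\cong V_G$, which depends only on the type of $\Gamma$. Lemma 2.1 gives all the assertions of the theorem. ∎

### 6.3. Proofs of the corollaries

*Proof of Corollary 1.3.* By Lemma 4.3, $V_G\cong V(\mathcal R^*)$ for some finite glue graph $\mathcal R$. Let $\mathcal K$ be the set of probability measures on its bi-infinite edge paths that are invariant under the shift and under reversal. As the set of invariant measures of a group action, $\mathcal K$ is a metrizable Choquet simplex.

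Periodic measures are dense among the invariant measures of an irreducible subshift of finite type. Their symmetrizations are therefore dense in $\mathcal K$, and they are extreme points. Up to affine homeomorphism, there is only one non-trivial metrizable Choquet simplex with dense extreme points [LOS]. So $\mathcal K$ is the Poulsen simplex.

For quasi-additive $f$, the limit
$$\hat f(\mu)=\lim_{n\to\infty}\frac1n\int f(x_1\cdots x_n)\,d\mu$$
is uniform in $\mu\in\mathcal K$. It defines a continuous affine function. Closing paths up to loops shows that $\hat f\ge0$ exactly when $f$ is bounded below.

The functions counting occurrences of a fixed path and its reversal are quasi-additive. Their images separate the points of $\mathcal K$, and their span contains the constants. By Hahn–Banach, this span is dense among the continuous affine functions. Hence $\mathscr D_\Gamma$ embeds isometrically as a dense subset of the complete space in the statement. ∎

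*Proof of Corollary 1.4.* Take $k=3$ in free type and $k=2$ in mirror type. Then $\Gamma'=F_n*\mathbb Z/k$ has the same type as $\Gamma$. Extending automorphisms by the identity on $\mathbb Z/k$ embeds $\mathrm{Aut}(F_n)$ in $\mathrm{Out}(\Gamma')$. The latter acts metrically properly by isometries on $\mathscr D_{\Gamma'}$ [OR, Theorem 1.6]. Apply Theorems 1.2 and 1.1. ∎

## 7. Some questions

Our results leave one case of the classification undecided. Mirror type glue is needed in Lemma 4.2 and Proposition 4.4 to handle palindromes, and we have not found a way to do without it.

**Question 7.1.** Are $\mathscr D_{F_2}$ and $\mathscr D_{\mathrm{PSL}_2(\mathbb Z)}$ isometric?

**Question 7.2.** Is the Manhattan bicombing the only geodesic bicombing of $\mathscr D_\Gamma$ that is invariant under all isometries?
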